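\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\fm{\mathfrak m}
\newcommand\cW{\mathcal W}
\newcommand\cH{\mathcal H}
\newcommand\bw{\boldsymbol\omega}
\newcommand\dd{\,\mathrm d}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\LE{\operatorname{LE}}
\newcommand\supp{\operatorname{supp}}
\newcommand\sB{\mathsf B}
\newcommand\sK{\mathsf K}
\newcommand\sL{\mathsf L}
\newcommand\sN{\mathsf N}
\newcommand\sR{\mathsf R}
\newcommand\bB{\mathbf B}
\newcommand\bG{\mathbf G}
\newcommand\bK{\mathbf K}
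\newcommand\bL{\mathbf L}
\newcommand\bN{\mathbf N}
\newcommand\bR{\mathbf R}
\newcommand\bS{\mathbf S}
\newcommand\bV{\mathbf V}

\title{The BKT duality beyond the exponential scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{classical XY model} on the square lattice is dual to an integer-valued \emph{height function}. Lammers proved that their correlation lengths differ by a factor two. We find the exact asymptotics behind this identity, in every direction and at every temperature above the Berezinskii--Kosterlitz--Thouless point. The two-point function behaves like $|x|^{-1/2}e^{-\nu(x)}$ and the height covariance like $|x|^{-2}e^{-2\nu(x)}$, with positive analytic amplitudes and relative error $O(1/|x|)$. The covariance is therefore smaller than the squared two-point function by a factor of order exactly $|x|$. We also prove that both correlation lengths are analytic in the temperature throughout this phase.
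\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

This article concerns the XY model on $\Z^2$ at inverse temperature $\beta>0$ and its dual height function; both are defined in Subsection~\ref{ss:def}. Write $G(x)$ for the two-point function of the spins, and $\Cov(x)$ for the covariance of the heights at two faces which differ by $x$. The Berezinskii--Kosterlitz--Thouless (BKT) point $\beta_c$ separates two regimes.
\begin{itemize}
\item \textbf{Massive phase ($\beta<\beta_c$).} There is a norm $\nu=\nu_\beta$ with $G(x)=e^{-\nu(x)+o(|x|)}$. The main theorem of Lammers~\cite{Lam23} states that $\Cov(x)=e^{-2\nu(x)+o(|x|)}$. In terms of correlation lengths, $\xi_{\mathrm{XY}}=2\,\xi_{\mathrm{Height}}$.
\item \textbf{BKT phase ($\beta\geq\beta_c$).} The function $G$ decays polynomially and the covariance is infinite~\cite{EL23,Lam23}.
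\end{itemize}
The two functions can thus be compared only in the massive phase, where this theorem leaves a factor $e^{o(|x|)}$ undetermined. We determine that factor.

\begin{maintheorem}\label{thm:main}
For every $\beta\in(0,\beta_c)$ there are strictly positive real-analytic functions $\Psi$ and $\Phi$ on the unit circle such that, as $|x|\to\infty$ and uniformly in $\hat x:=x/|x|$,
\begin{align}
G(x)&=\frac{\Psi(\hat x)}{|x|^{1/2}}\,e^{-\nu(x)}\big(1+O(|x|^{-1})\big),\label{eq:mainG}\\
\Cov(x)&=\frac{\Phi(\hat x)}{|x|^{2}}\,e^{-2\nu(x)}\big(1+O(|x|^{-1})\big).\label{eq:mainC}
\end{align}
In particular,
\[
\Cov(x)=\frac{\Phi(\hat x)}{\Psi(\hat x)^2}\cdot\frac{G(x)^2}{|x|}\,\big(1+O(|x|^{-1})\big).
\]
\end{maintheorem}

To our knowledge, neither power of $|x|$ was known outside the perturbative regime. Two limitations should be stated.
\begin{itemize}
\item \textbf{The near-critical regime.} Our constants depend on $\beta$, and we claim no uniformity as $\beta\uparrow\beta_c$.
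\item \textbf{The Villain model.} The identity of correlation lengths in~\cite{Lam23} also covers the Villain model. We do not prove the analogue of Theorem~\ref{thm:main} for it.
\end{itemize}

Subsection~\ref{ss:back} reviews earlier work, Subsections~\ref{ss:def} and~\ref{ss:ext} collect the definitions and the quoted results, and Subsection~\ref{ss:over} explains the proof. Subsection~\ref{ss:an} states a second theorem, on the dependence of $\nu_\beta$ on $\beta$.

\subsection{Background and historical context}\label{ss:back}

Fr\"ohlich and Spencer~\cite{FS81} proved that the BKT phase exists. Van Engelenburg and Lis~\cite{EL23} and Aizenman, Harel, Peled, and Shapiro~\cite{AHPS} showed that delocalisation of the height function excludes exponential decay for the spins. Lammers~\cite{Lam23} obtained the converse and the factor two, building on his dichotomy theory~\cite{Lam22}. Since then, Van Engelenburg and Lis~\cite{EL25} have related the covariances of the gradients in the two models, and Durand and Lammers~\cite{DL26} have identified the XY mass with the slope of the surface tension at its corner. Recent preprints of OpenAI~\cite{OAI} treat the essential singularity of the correlation length, the critical exponent $1/4$, and Gaussian scaling limits. They concern $\beta_c$, the approach to it, and the massless phase, and are not used here.

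Equation~\eqref{eq:mainG} is the \emph{Ornstein--Zernike law}. Expansion methods give such laws at very high temperature~\cite{PL78,BF85}. Non-perturbative proofs exist for the self-avoiding walk~\cite{Iof98}, the Ising model~\cite{CIV03}, and related models; see the survey~\cite{OVs}.

The power $|x|^{-2}$ in~\eqref{eq:mainC} is the signature of two directed paths which avoid each other. It was found by Wu~\cite{Wu66} in the exactly solved Ising model. Campanino, Ioffe, and Louidor~\cite{CIL10} proved it for finite connections in planar Bernoulli percolation. For dependent models the paths interact, and one must show that the interaction does not pin them together~\cite{IST15}. Ott and Velenik~\cite{OV19} and D'Alimonte~\cite{DA23} overcame this for even Ising correlations and for random-cluster interfaces, with estimates that are sharp up to constants. Here we need the constant itself.

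\subsection{Definitions of the two models}\label{ss:def}

\subsubsection*{The XY model}
Let $\Lambda\subset\Z^2$ be finite, with nearest-neighbour adjacency matrix $A$. Following~\cite{Lam23}, we attach the couplings to the vertices. For $T\in[0,\infty)^\Lambda$ and $\sigma\in(\mathbb S^1)^\Lambda$, put $\psi_u:=\sqrt{T_u}\,\sigma_u$ and
\[
Z_T:=\int\exp\Big(\sum_{u,v}A_{uv}\psi_u\bar\psi_v\Big)\dd\sigma ,
\]
where $\mathrm d\sigma$ is the Haar probability measure. Let $\langle\cdot\rangle_T$ be the associated Gibbs expectation. The edge $uv$ has coupling constant $2\sqrt{T_uT_v}$, so inverse temperature $\beta$ corresponds to $T\equiv b:=\beta/2$. We set $G(x):=\lim_{\Lambda\uparrow\Z^2}\langle\sigma_0\bar\sigma_x\rangle_b$.

\subsubsection*{The dual height function}
Expanding the exponential gives
\[
Z_T=\sum_{\mathbf n}\prod_{uv}\frac{(T_uT_v)^{\mathbf n_{uv}/2}}{\mathbf n_{uv}!},
\]
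where $\mathbf n$ runs over the $\Z_{\geq0}$-valued functions on directed edges with equal inflow and outflow at each vertex. Let $\E_T$ be the expectation defined by these weights. The \emph{height} $h_x$ is the winding number of $\mathbf n$ around the face with lower-left corner $x$. Thus the height to the left of an edge $uv$ exceeds the height to its right by $\mathbf n_{uv}-\mathbf n_{vu}$. We set $\Cov(x):=\lim_{\Lambda\uparrow\Z^2}\E_b[h_0h_x]$.

\subsection{External ingredients}\label{ss:ext}

\subsubsection*{Correlation inequalities}
Ginibre's inequality~\cite{Gin70} says that, for nonnegative couplings, the observables $\operatorname{Re}\sigma_u\bar\sigma_v$ have nonnegative expectations and covariances. Hence two-point functions increase with the couplings. We also use that $G(x+y)\geq G(x)G(y)$ \cite[Lemma~19]{EL23}.

By subadditivity, $\nu(x):=-\lim_n\frac1n\log G(nx)$ exists and extends to a seminorm with the symmetries of the lattice, and $G\leq e^{-\nu}$. The \emph{mass} is $\fm:=\nu(e_1)$, and $\beta_c:=\sup\{\beta:\fm>0\}$. From now on $\beta\in(0,\beta_c)$ is fixed. Symmetry and convexity give $\fm\|x\|_\infty\leq\nu(x)\leq\fm\|x\|_1$. Define
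\[
\cW:=\{t\in\R^2:t\cdot x\leq\nu(x)\text{ for all }x\};\qquad E(s):=\max\{t_1:(t_1,s)\in\cW\}\quad(|s|<\fm).
\]
The function $E$ is even, concave, and positive, with $E(0)=\fm$. The point $(t_1,s)$ is interior to $\cW$ when $0\leq t_1<E(s)$. For $t$ in the interior of $\cW$, the sum $\sum_xG(x)e^{t\cdot x}$ is finite.

\subsubsection*{Fomin's identity}
Walks, their visit counts $k(\cdot)$, and their loop erasures $\LE(\cdot)$ are defined in Section~\ref{sec:walk}. Suppose that, in some graph, every walk $u_1\to v_2$ meets every walk $u_2\to v_1$. Give each pair of walks a summable weight depending only on $k(\omega^1)+k(\omega^2)$. Then the weight of the pairs $(u_1\to v_1,u_2\to v_2)$, minus the weight of the pairs $(u_1\to v_2,u_2\to v_1)$, equals the weight of the pairs of the first kind with $\omega^2\cap\LE(\omega^1)=\varnothing$. This is \cite[Theorem~6.1]{Fom01}, read coefficient by coefficient.

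\subsubsection*{Singularity analysis}
Let $f$ be holomorphic on $\{|z|<1+\delta\}\setminus[1,\infty)$. Suppose that near $z=1$ it is a holomorphic function $f_0+f_1\kappa+\cdots$ of $\kappa=\sqrt{1-z}$. Then its $n$-th Taylor coefficient at $0$ is
\begin{equation}\label{eq:FO}
-\frac{f_1}{2\sqrt\pi}\,n^{-3/2}+O(n^{-5/2}),
\end{equation}
uniformly over families with common domains and bounds~\cite[Chapter~VI]{FS09}.

\subsection{Innovations and proof overview}\label{ss:over}

\textbf{Part~\ref{part:one} (Sections~\ref{sec:walk}--\ref{sec:gap}).}
We use the walk expansion of Brydges, Fr\"ohlich, and Spencer~\cite{BFS82}. The two-point function is a sum over one walk. A second difference of the covariance is an \emph{antisymmetrised} sum over two unconstrained walks. We build an exact renewal structure for one and two walks at once. Its weights are positive by Ginibre's inequality; the decoupling is in the spirit of~\cite{OV18}. The irreducible pieces have exponential tails. We prove this by coarse-graining, as in~\cite{Iof98,CIV03}, and by a counting argument modelled on Kesten's pattern theorem~\cite{Kes63}.

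\textbf{Part~\ref{part:two} (Sections~\ref{sec:one}--\ref{sec:an}).}
One walk is then handled by renewal theory. For two walks, the distance between them is a one-dimensional particle in a short-range potential, and~\eqref{eq:mainC} comes from a square-root singularity of its Green function on odd functions. There are two obstacles.
\begin{enumerate}
\item \textbf{Pinning.} Disjoint walks attract each other, so a bound state or a threshold resonance could change the singularity. The absolute value of an odd such state would be subharmonic and vanish at the origin. Lemma~\ref{lem:thr} shows that this is incompatible with Ginibre's inequality.
\item \textbf{Cancellation.} The antisymmetrised sum has no sign, so the amplitude could vanish. Fomin's identity converts it into a sum over polygons, and polygons count positively towards the covariance (Lemma~\ref{lem:low}).
\end{enumerate}
The proof does not use the dichotomy theory of~\cite{Lam22}.

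\subsection{Analyticity in the temperature}\label{ss:an}

Lammers conjectured that the decay rate of a localised height function is analytic in the potential~\cite[Subsection~1.2]{Lam22}. We prove this along the family of potentials dual to the XY model. The corresponding statement for the free energy is due to D'Alimonte and Lammers~\cite{DAL26}.

\begin{maintheorem}\label{thm:an}
The map $(\beta,x)\mapsto\nu_\beta(x)$ is real-analytic on $(0,\beta_c)\times(\R^2\setminus\{0\})$. In particular, $\xi_{\mathrm{XY}}=2\,\xi_{\mathrm{Height}}$ is a real-analytic function of $\beta\in(0,\beta_c)$.
\end{maintheorem}

We prove this in Section~\ref{sec:an}. Throughout, $c$ and $C$ are positive constants which may change from line to line and never depend on $\Lambda$ or $T$.

\part{The renewal framework}\label{part:one}

\section{The walk expansion}\label{sec:walk}

A \emph{walk} $\omega$ is a nonempty finite sequence of vertices in which consecutive terms are neighbours. Let $|\omega|$ be its number of terms, $k(\omega)_u$ its number of visits to $u$, $X(\omega)$ its last vertex minus its first, and $\LE(\omega)$ its chronological loop erasure. For a tuple $\bw$ of walks, $|\bw|$, $k(\bw)$, and $X(\bw)$ are the sums over the components.

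Let $\rho_0:=\delta_0$ and $\rho_j(\mathrm d\tau):=\tau^{j-1}\mathrm d\tau/(j-1)!$ on $[0,\infty)$, so that $\rho_i*\rho_j=\rho_{i+j}$. For $k:\Lambda\to\Z_{\geq0}$, put $\rho_k:=\bigotimes_u\rho_{k_u}$ and
\[
Q_T(k):=\int_{\tau\leq T}\frac{Z_{T-\tau}}{Z_T}\dd\rho_k(\tau);\qquad Q_T(\bw):=Q_T(k(\bw)).
\]
Write $g_T(u,v)$ for the sum of $Q_T$ over walks $u\to v$, and $g_T(u,v;u',v')$ for its sum over pairs of walks $(u\to v,u'\to v')$. Both are unchanged if a walk is reversed.

A \emph{polygon} is an oriented self-avoiding cycle of length at least four. List its vertices as $\eta=(\eta_1,\dots,\eta_l)$, starting from any root, and let $P_T(\eta)$ be the sum of $Q_T(\omega)$ over the walks with $\LE(\omega)=\eta$. Finally, $T^v$ denotes $T$ with its value at $v$ replaced by zero.

\begin{lemma}[Walk expansion]\label{lem:walk}
The weight $P_T(\eta)$ does not depend on the root, and
\begin{align}
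\langle\psi_u\bar\psi_v\rangle_T&=g_T(u,v),\label{eq:2pt}\\
\langle\psi_u\bar\psi_v\psi_{u'}\bar\psi_{v'}\rangle_T&=g_T(u,v;u',v')+g_T(u,v';u',v),\label{eq:4pt}\\
Z_T&=\sum_{\omega:v\to v}\int_{\tau\leq T}Z_{(T-\tau)^v}\dd\rho_{k(\omega)-1_v}(\tau),\label{eq:rem}\\
\E_T[h_xh_{x'}]&=\sum_{\eta\text{ surrounding both faces}}P_T(\eta).\label{eq:poly}
\end{align}
\end{lemma}

The first two identities come from~\cite{BFS82}. The last two are forms of the exploration and of the cycle formula in~\cite{Lam23}. We include a common proof; the determinant computation is in the style of~\cite{Ken11}.

\begin{proof}
Vertices with $T_u=0$ may be deleted. Multiply~\eqref{eq:2pt}, \eqref{eq:4pt}, and~\eqref{eq:poly} by $Z_T$. Since $Q_T(k)\leq\prod_uT_u^{k_u}/k_u!$, all expressions are continuous on $(0,\infty)^\Lambda$ and grow at most exponentially. It therefore suffices to compare their Laplace transforms in $T$ at large $\lambda\in\R^\Lambda$.

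The measure $\mathrm dT_u\,\mathrm d\sigma_u$ is $1/\pi$ times Lebesgue measure for $\psi_u$. So the transform of $Z_T$ is the Gaussian integral $1/\Delta$, where $\Delta:=\det(\lambda-A)$. The transform of $Z_TQ_T(k)$ is $\lambda^{-k}/\Delta$. The Gaussian covariance is
\[
(\lambda-A)^{-1}_{uv}=\sum_{\omega:u\to v}\lambda^{-k(\omega)},
\]
so Wick's rule gives~\eqref{eq:2pt} and~\eqref{eq:4pt}. Let $\Delta_S$ be the principal minor indexed by $S$. The transform of~\eqref{eq:rem} is Cramer's rule $1/\Delta=(\lambda-A)^{-1}_{vv}/\Delta_{\Lambda\setminus v}$.

For~\eqref{eq:poly}, insert phases in $A$ along rays from the two faces, so that a closed walk with winding numbers $j,j'$ acquires the factor $e^{i(aj+a'j')}$. This turns $Z_T$ into $Z_T\E_T[e^{i(ah_x+a'h_{x'})}]$, with transform $1/\Delta(a,a')$. In the permutation expansion of $\Delta(a,a')$, a polygon and its reversal jointly carry $-2\cos(aj+a'j')$, and two-cycles carry no phase. At the origin, the first derivatives therefore vanish and $\partial_a\partial_{a'}\Delta=\sum_\eta\Delta_{\Lambda\setminus\eta}$, summed over the polygons surrounding both faces. Hence $Z_T\E_T[h_xh_{x'}]$ has transform $\Delta^{-2}\sum_\eta\Delta_{\Lambda\setminus\eta}$.

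By Cramer's rule, $\Delta_{\Lambda\setminus\eta}/\Delta$ is the product over $i$ of the sums of $\lambda^{-k(\omega)}$ over walks $\eta_i\to\eta_i$ avoiding $\eta_1,\dots,\eta_{i-1}$. Concatenating these walks produces each walk with loop erasure $\eta$ exactly once. So $\Delta_{\Lambda\setminus\eta}/\Delta^2$ is the transform of $Z_TP_T(\eta)$, for any root.
\end{proof}

\section{Consequences of the Ginibre inequality}\label{sec:gin}

In this section $T\in[0,b]^\Lambda$.

\begin{lemma}[Erasure]\label{lem:erase}
For all $k$, $u$, and $v$,
\[
\sum_{\omega:u\to v}Q_T(k+k(\omega))\leq g_T(u,v)\,Q_T(k)\leq b\,G(v-u)\,Q_T(k).
\]
\end{lemma}

\begin{proof}
The left side equals $\int_{\tau\leq T}(Z_{T-\tau}/Z_T)\,g_{T-\tau}(u,v)\dd\rho_k(\tau)$. By~\eqref{eq:2pt} and Ginibre's inequality, $g_{T-\tau}(u,v)\leq g_T(u,v)\leq bG(v-u)$.
\end{proof}

\begin{lemma}[Length estimate]\label{lem:len}
If $t$ is interior to $\cW$, then there are $\varepsilon,C>0$ such that, for all $k$ and $u$,
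\[
\sum_{\omega\text{ starting at }u}Q_T(k+k(\omega))\,e^{t\cdot X(\omega)+\varepsilon|\omega|}\leq C\,Q_T(k).
\]
\end{lemma}

\begin{proof}
Put $\chi:=b\sum_xG(x)e^{t\cdot x}$ and $d:=\sum_{v\sim0}e^{t\cdot v}$. Cut $\omega$ at $j$ of its edges, and erase the $j+1$ pieces from last to first. This gives
\[
\sum_\omega\binom{|\omega|-1}{j}Q_T(k+k(\omega))\,e^{t\cdot X(\omega)}\leq\chi\,(\chi d)^j\,Q_T(k).
\]
Multiply by $(2\chi d)^{-j}$ and sum over $j$.
\end{proof}

For $\tau\in[0,b]^\Lambda$, put $F(\tau):=\log(Z_{b-\tau}/Z_b)$. The lower bound in the next lemma goes back to~\cite{Fro82}; see also~\cite{Lam23}.

\begin{lemma}[Mixing]\label{lem:mix}
The function $F$ is non-increasing, and varies by at most $4\beta$ when $\tau$ is changed at one vertex. If $\tau,\tau_1,\tau_2\geq0$, if $\tau+\tau_1+\tau_2\leq b$, and if $\tau_1,\tau_2$ have disjoint supports, then
\[
0\leq F(\tau+\tau_1+\tau_2)-F(\tau+\tau_1)-F(\tau+\tau_2)+F(\tau)\leq C\sum_{u\in\supp\tau_1}\sum_{v\in\supp\tau_2}e^{-\fm\|u-v\|_\infty}.
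\]
The constant $C$ is locally uniform in $\beta$.
\end{lemma}

\begin{proof}
Use the coordinates $\alpha_u:=\sqrt{2T_u}\in[0,\sqrt\beta]$ and write $\phi_{uv}:=\operatorname{Re}\sigma_u\bar\sigma_v$. Then $\partial_{\alpha_u}\log Z_T=\sum_{v\sim u}\alpha_v\langle\phi_{uv}\rangle_T$ lies in $[0,4\sqrt\beta]$, which gives the first claim. For $u\neq v$,
\[
\partial_{\alpha_u}\partial_{\alpha_v}\log Z_T=1_{u\sim v}\langle\phi_{uv}\rangle_T+\sum_{u'\sim u,\ v'\sim v}\alpha_{u'}\alpha_{v'}\langle\phi_{uu'};\phi_{vv'}\rangle_T .
\]
This is nonnegative by Ginibre's inequality. Equation~\eqref{eq:4pt} and Lemma~\ref{lem:erase} give
\[
2\langle\phi_{uu'};\phi_{vv'}\rangle_T\leq G(u-v)G(u'-v')+G(u-v')G(u'-v).
\]
So the mixed derivative is at most $Ce^{-\fm\|u-v\|_\infty}$. Integrate it.
\end{proof}

\subsubsection*{The infinite-volume limit}
Taking $\tau=0$ and $\tau_2=b1_{\Lambda\setminus\Lambda'}$ in Lemma~\ref{lem:mix} shows that $F(\tau_1)$ decreases as the domain grows. It therefore converges to a finite limit, which has the symmetries of $\Z^2$. Until Section~\ref{sec:an}, the symbols $F$, $Q$, $g$, and $P$ refer to this limit, with $T\equiv b$. Lemmas~\ref{lem:len} and~\ref{lem:mix} remain valid.

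If $k_u=0$, then Lemma~\ref{lem:mix} puts $Q(k+j1_u)/Q(k)$ between $e^{-4\beta}b^j/j!$ and $b^j/j!$. For arbitrary $k$ we deduce the \emph{finite energy} bound
\begin{equation}\label{eq:fe}
\frac{c}{k_u+1}\leq\frac{Q(k+1_u)}{Q(k)}\leq C.
\end{equation}

\begin{proposition}\label{pro:inf}
We have $bG(x)=g(0,x)$ and
\begin{equation}\label{eq:cov}
\Cov(x)=\sum_{\eta\text{ surrounding the faces }0\text{ and }x}P(\eta)\leq Ce^{-c|x|}.
\end{equation}
If $x_1\geq1$, then $D(x):=\Cov(x+e_1)+\Cov(x-e_1)-2\Cov(x)$ satisfies
\begin{equation}\label{eq:D}
D(x)=2g(e_2,x+e_2;0,x)-2g(e_2,x;0,x+e_2).
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:len} with $t=0$ bounds the contribution of long walks uniformly in $\Lambda$, so~\eqref{eq:2pt} and~\eqref{eq:4pt} pass to the limit. A polygon in~\eqref{eq:cov} uses the edge between $(-j,0)$ and $(-j,1)$ for some $j\geq0$, and then has length at least $j+\|x\|_\infty$. Root it at an endpoint of this edge. The same lemma now justifies the limit in~\eqref{eq:poly} and gives the exponential bound.

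For distinct directed edges, differentiation in the entries of $A$ gives $\E_b[\mathbf n_{uv}\mathbf n_{u'v'}]=\langle\psi_u\bar\psi_v\psi_{u'}\bar\psi_{v'}\rangle_b$. By~\eqref{eq:4pt} and reversal of walks,
\[
\E_b[(\mathbf n_{uv}-\mathbf n_{vu})(\mathbf n_{u'v'}-\mathbf n_{v'u'})]=2g_b(u,v';v,u')-2g_b(u,u';v,v').
\]
For $(u,v,u',v')=(0,e_2,x,x+e_2)$, the left side is $\E_b[(h_{-e_1}-h_0)(h_{x-e_1}-h_x)]$, which tends to $-D(x)$.
\end{proof}

Equation~\eqref{eq:D} is the covariance duality of~\cite{EL25}, written in terms of walks.

\section{Links and renewals}\label{sec:link}

\emph{Column $i$} is the set $\{i\}\times\Z$, and \emph{line $l$} is the vertical line between columns $l$ and $l+1$. Let $\tau:\Z^2\to[0,b]$ have finite support, with $a_i$ vertices of the support in column $i$. Let $F_{ij}$ be the value of $F$ on the restriction of $\tau$ to the columns $i,\dots,j$, with $F_{ij}:=0$ if $i>j$. For $i<j$, put
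\[
U_{ij}:=F_{ij}-F_{i+1,j}-F_{i,j-1}+F_{i+1,j-1}.
\]
This vanishes unless both columns meet the support. Lemma~\ref{lem:mix} gives
\begin{equation}\label{eq:U}
0\leq U_{ij}\leq Ca_ie^{-c(j-i)},
\end{equation}
and telescoping gives $F(\tau)=\sum_lF_{ll}+\sum_{i<j}U_{ij}$.

\begin{definition}[Configurations]
A \emph{configuration} consists of a tuple $\bw$ of one or two walks, a function $\tau\leq b$, and a set $I$ of pairs $i<j$ called \emph{links}. Its weight is
\begin{equation}\label{eq:weight}
\prod_le^{F_{ll}}\prod_{(i,j)\in I}(e^{U_{ij}}-1)\dd\rho_{k(\bw)}(\tau).
\end{equation}
\end{definition}

Equivalently, $(\bw,\tau)$ has weight $e^{F(\tau)}\mathrm d\rho_{k(\bw)}(\tau)$, and given $\tau$ the links are present independently with probabilities $1-e^{-U_{ij}}$. We call $U_{ij}$ the \emph{intensity}. The total weight of $\bw$ is $Q(\bw)$.

\begin{definition}[Renewals]
Suppose that all walks start in column $0$ and end in column $n\geq0$, and let $0\leq l<n$. Line $l$ is a \emph{cut} if each walk crosses it exactly once. A link $(i,j)$ \emph{covers} it if $i\leq l<j$. A \emph{renewal} is an uncovered cut, and a configuration without renewals is \emph{irreducible}. A \emph{bridge of width $n+1$} is a configuration whose walks stay in the columns $0,\dots,n$.
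\end{definition}

At a renewal, a configuration splits into two configurations on disjoint sets of columns, and~\eqref{eq:weight} is the product of their weights. Splitting at all renewals gives a unique decomposition into irreducible pieces.

\section{The renewal estimate}\label{sec:gap}

Fix $s\in(-\fm,\fm)$ and put $t:=(E(s),s)$. Fix one or two starting vertices in column $0$. Let $\mu_n$ be the measure on configurations ending in column $n$ given by~\eqref{eq:weight} times $e^{t\cdot X(\bw)}$. All bounds below are uniform in the starting vertices.

For $0<\delta\leq t_1$, apply Lemma~\ref{lem:len} at $t-\delta e_1$ to each walk. This gives
\begin{equation}\label{eq:mass}
\mu_n[e^{\varepsilon_\delta|\bw|}]\leq C_\delta e^{2\delta n},\qquad\text{and hence}\qquad\mu_n[1]\leq e^{o(n)}.
\end{equation}

\begin{proposition}[Renewal estimate]\label{pro:gap}
There are $\varepsilon,C>0$ such that
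\[
\sum_{n\geq0}\mu_n\big[e^{\varepsilon|\bw|};\text{irreducible}\big]\leq C.
\]
This remains true if, given $\tau$, the links are sampled with other intensities obeying a bound of the form~\eqref{eq:U}. The constants depend on the intensities only through that bound.
\end{proposition}

\begin{proof}
By~\eqref{eq:mass}, there are $M$ and $\varepsilon$ with $\mu_n[e^{\varepsilon|\bw|};|\bw|>Mn]\leq Ce^{-n}$. After decreasing $\varepsilon$, it therefore suffices to prove that, for large $n$,
\[
\mu_n[|\bw|\leq Mn,\text{ irreducible}]\leq e^{-cn}.
\]

\emph{Step 1: there is little backtracking.}
Let $L\geq2$ and $N:=\lfloor n/L\rfloor$. Split each walk just before its first visits to the columns $L,2L,\dots,NL$, into \emph{segments} numbered $0,\dots,N$. Segment $j$ starts in column $jL$ and has horizontal displacement in $[0,L)$. If $j<N$, it stays to the left of column $(j+1)L$ and ends next to it. The \emph{depth} $d\geq0$ of a walk is the distance from its starting column to its leftmost column.

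Let $\delta:=t_1/100$. We claim that
\begin{equation}\label{eq:depth}
\sum_\omega Q(k+k(\omega))\,e^{t\cdot X(\omega)+t_1d/2}\leq Ce^{\delta L}Q(k),
\end{equation}
where the sum is over walks from a given vertex with horizontal displacement in $[0,L)$, and $C$ does not depend on $L$. If $d\geq1$, split $\omega$ just after its first visit to its leftmost column. By Lemma~\ref{lem:len} at $t-\delta e_1$, the second piece contributes at most $Ce^{\delta(L+d)}$. By the same lemma at $(0,s)$, the first piece contributes at most $Ce^{-t_1d}$. If $d=0$, no splitting is needed. Summing over $d$ gives~\eqref{eq:depth}.

Let $d_{\mathrm{tot}}$ be the sum of the depths of all segments. Apply~\eqref{eq:depth} to the segments one at a time, from last to first. For $L$ large enough, which we now fix,
\[
\mu_n[e^{t_1d_{\mathrm{tot}}/2}]\leq(Ce^{\delta L})^{2(N+1)}\leq e^{4\delta(n+L)}.
\]
Hence $\mu_n[d_{\mathrm{tot}}>n/4]\leq Ce^{-cn}$.

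\emph{Step 2: there are many cuts.}
Suppose that $|\bw|\leq Mn$ and $d_{\mathrm{tot}}\leq n/4$, and put $M':=16ML$. Call $j\in\{0,\dots,N-1\}$ \emph{available} if:
\begin{itemize}
\item no segment with a number larger than $j$ visits column $jL$;
\item the segments numbered $j$ have at most $M'$ terms in total;
\item the walks make at most $M'$ visits to the columns $jL,\dots,(j+1)L-1$.
\end{itemize}
The first condition fails for at most $d_{\mathrm{tot}}/L$ indices, and each of the others for at most $n/(16L)$. So at least $N/2$ indices are available.

To \emph{straighten} an available index $j$, replace each segment numbered $j$ by the shortest walk with the same endpoints which moves first horizontally and then vertically. Line $jL$ then becomes a cut, and $X(\bw)$ is unchanged. Straightening a set $S$ of $m$ available indices removes at most $M'm$ visits. It adds at most $M'm$ visits, each at a vertex visited at most $2M'$ times. By~\eqref{eq:fe}, the weight is multiplied by at least $c^m$.

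Let $\alpha>0$ be small and $m:=\lceil\alpha N\rceil$. Let $\Omega$ be the set of tuples as above with fewer than $m$ cuts. Consider the straightening map on pairs $(\bw,S)$ with $\bw\in\Omega$ and $|S|=m$. A new cut must have been crossed by a removed segment, so each image has at most $(M'+1)m$ cuts. Given the image, there are thus at most $2^{(M'+1)m}$ choices for $S$, and then at most $C^m$ choices for the removed segments. Therefore
\[
\binom{\lceil N/2\rceil}{m}c^m\mu_n[\Omega]\leq C^m\mu_n[1],
\]
with $c,C$ independent of $\alpha$. The binomial coefficient is at least $(4\alpha)^{-m}$. For small $\alpha$ we get $\mu_n[\Omega]\leq e^{-m}\mu_n[1]\leq e^{-cn}$.

\emph{Step 3: some cut is uncovered.}
Fix $(\bw,\tau)$ with $|\bw|\leq Mn$ and with at least $m\geq\alpha'n$ cuts. In view of~\eqref{eq:mass}, it remains to show that all cuts are covered with probability at most $Ce^{-cn}$. Write~\eqref{eq:U} as $U_{ij}\leq Ca_ie^{-2c_0(j-i)}$, and note that $\sum_ia_i\leq Mn$.

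Call a link \emph{long} if $j-i>R$, and let $\Xi$ be the sum of $j-i$ over the long links. By independence,
\[
\E[e^{c_0\Xi}]\leq\exp\Big(\sum_{j-i>R}U_{ij}e^{c_0(j-i)}\Big)\leq\exp(Ce^{-c_0R}n).
\]
For large $R$, we thus have $\Xi\leq\alpha'n/2$ except with probability $e^{-cn}$. Condition on long links with this property.

The total intensity of the links covering line $l$ is $u_l:=\sum_{i\leq l<j}U_{ij}$, and $\sum_lu_l\leq C'n$. So at least $\alpha'n/4$ cuts avoid the long links and have $u_l\leq4C'/\alpha'$. Among them, select at least $\alpha'n/(4R)$ at mutual distance at least $R$. No short link covers two selected cuts. These cuts are therefore uncovered independently, each with probability at least $e^{-4C'/\alpha'}$.
\end{proof}

\part{Derivation of the asymptotics}\label{part:two}

\section{The two-point function}\label{sec:one}

Consider a single walk with vertical displacement $y$. We use the following total weights.
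\begin{itemize}
\item $\sB_n(y)$ counts bridges of width $n$, with $\sB_0:=\delta_0$. For $n\geq1$, $\sK_n(y)$ counts the irreducible ones.
\item $\sN_n(y)$ counts irreducible configurations from column $0$ to column $n$. Among these, $\sL_n(y)$ counts those staying in columns $\leq n$, and $\sR_n(y)$ those staying in columns $\geq0$.
\end{itemize}
For any such array, write $\hat f_n(\zeta):=\sum_yf_n(y)e^{\zeta y}$ and $f(w,\zeta):=\sum_nw^n\hat f_n(\zeta)$. Splitting at the renewals gives
\begin{equation}\label{eq:ren1}
\sB=\frac1{1-\sK};\qquad b\sum_{n\geq0}\sum_yG(n,y)w^ne^{\zeta y}=\sN+w\,\sL\,\sB\,\sR .
\end{equation}
By Proposition~\ref{pro:gap}, for each $s\in(-\fm,\fm)$ the series $\sK,\sL,\sR,\sN$ converge absolutely when $|w|<e^{E(s)+c}$ and $|\operatorname{Re}\zeta-s|<c$.

\begin{lemma}[Dispersion relation]\label{lem:disp}
We have $\sK(e^{E(s)},s)=1$. The function $E$ is real-analytic with $E''<0$, and the range of $E'$ is an open interval containing $[-1,1]$.
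\end{lemma}

\begin{proof}
If $\sK(e^{E(s)},s)>1$, then~\eqref{eq:ren1} diverges at some $w\in(1,e^{E(s)})$. This is impossible because $(\log w,s)$ is interior to $\cW$. If $\sK(e^{E(s)},s)<1$, then~\eqref{eq:ren1} converges at $w=e^{E(s)+\delta}$ for some $\delta>0$. But $t':=(E(s)+\delta,s)\notin\cW$, so some $x\in\Z^2$ has $t'\cdot x>\nu(x)$. Necessarily $x_1>0$, and the terms at multiples of $x$ are unbounded. This proves the first claim.

Analyticity follows from the implicit function theorem. Differentiating twice gives
\[
\sum_{n,y}\sK_n(y)e^{nE+sy}\big((nE'+y)^2+nE''\big)=0.
\]
Bridges of width one are irreducible, so $\sK_1(y)>0$ for all $y$, and hence $E''<0$. As $E$ is even and $E(0)=\fm$, there is now an $s_*\in(0,\fm)$ with $E(s_*)=s_*$. Symmetry of $\cW$ in the diagonal forces $E'(s_*)=-1$, and then $E'(-s_*)=1$.
\end{proof}

Each $x=(n,y)$ in an open cone containing $\{n>0,\,|y|\leq n\}$ thus determines a unique $s=s(x)$ with $E'(s)=-y/n$. This $s$ is analytic in $\hat x$, and
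\begin{equation}\label{eq:leg}
\nu(x)=nE(s)+sy.
\end{equation}

Since $\sK_1(0),\sK_1(1)>0$, the only zero of $1-\sK(w,s+i\theta)$ with $|w|\leq e^{E(s)}$ and $|\theta|\leq\pi$ is at $(w,\theta)=(e^{E(s)},0)$, and it is simple in $w$. Put $a(\zeta):=1/(w\,\partial_w\sK)$ at $w=e^{E(\zeta)}$; this is positive for real $\zeta$. The residue theorem, and then $E''<0$, give
\begin{align}
\hat\sB_n(\zeta)&=a(\zeta)e^{-nE(\zeta)}+O(e^{-n(E(s)+c)})&&\text{for complex $\zeta$ near $s$},\label{eq:B1}\\
|\hat\sB_n(s+i\theta)|&\leq Ce^{-nE(s)-cn\theta^2}&&\text{for $|\theta|\leq\pi$},\label{eq:B2}
\end{align}
locally uniformly in $s$.

\begin{lemma}[Inversion]\label{lem:inv}
Let $\ell\in\{1,2\}$ and $\varphi_n(\zeta):=\sum_yf(n,y)e^{\ell\zeta y}$. Suppose that $\varphi_n=n^{-\alpha}e^{-\ell nE}(H+O(1/n))$, with $H$ holomorphic, uniformly on a complex neighbourhood of each $s\in(-\fm,\fm)$. Suppose also that $e^{\ell nE(s)}\varphi_n(s+i\theta)$ decays exponentially in $n$, locally uniformly in $s$ and in $0<|\theta|\leq\pi/\ell$. Then, locally uniformly in $s=s(n,y)$,
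\[
f(n,y)=n^{-\alpha-1/2}e^{-\ell\nu(n,y)}\Big(\sqrt{\tfrac{\ell}{2\pi|E''(s)|}}\,H(s)+O(1/n)\Big).
\]
\end{lemma}

\begin{proof}
Write $f(n,y)=\frac\ell{2\pi}\int_{-\pi/\ell}^{\pi/\ell}\varphi_n(s+i\theta)e^{-\ell(s+i\theta)y}\dd\theta$. Only small $\theta$ matter. By~\eqref{eq:leg}, the exponent there is $-\ell\nu(n,y)-\ell n|E''(s)|\theta^2/2+O(n\theta^3)$. Apply Laplace's method.
\end{proof}

\begin{proof}[Proof of Equation~\eqref{eq:mainG}]
By~\eqref{eq:ren1}, the array $bG$ satisfies~\eqref{eq:B1} and~\eqref{eq:B2}, with $a$ replaced by $aw\sL\sR$ evaluated at $w=e^{E(\zeta)}$. This amplitude is positive for real $\zeta$. Lemma~\ref{lem:inv} with $\ell=1$ and $\alpha=0$ proves~\eqref{eq:mainG} in a cone containing $\{|y|\leq n\}$. The lattice symmetries give the other directions.
\end{proof}

\section{The pair of walks}\label{sec:two}

Consider two walks starting at heights $y_1,y_2$ and ending at heights $y_1',y_2'$. The total weights depend on these only through
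\[
r:=y_1-y_2;\qquad r':=y_1'-y_2';\qquad Y:=y_1'+y_2'-y_1-y_2.
\]
Define $\bB,\bK,\bL,\bR,\bN$ as in Section~\ref{sec:one}, but for pairs, and let $\bG$ count all configurations. We sum against $w^ne^{\zeta Y}$ and view the results as matrices indexed by $r,r'\in\Z$. Then
\begin{equation}\label{eq:ren2}
\bB=\sum_{j\geq0}\bK^j;\qquad\bG=\bN+w\,\bL\bB\bR.
\end{equation}
The \emph{free pair} consists of two independent one-walk configurations, and its renewals are their common renewals. Its matrices $\bB_0$ and $\bK_0$ satisfy $\bB_0=\sum_j\bK_0^j$. Put $\bV:=\bK-\bK_0$.

We use two symmetries.
\begin{itemize}
\item Exchanging the walks shows that each of these matrices $\mathbf M$ satisfies $\mathbf M(-r,-r')=\mathbf M(r,r')$. It therefore acts on odd functions, through the matrix
\[
\mathbf M^-(r,r'):=\mathbf M(r,r')-\mathbf M(r,-r')\qquad(r,r'\geq1).
\]
\item Rotating a bridge by $\pi$, reversing both walks, and exchanging them swaps $r$ with $r'$ and preserves $Y$. So $\bB,\bK,\bB_0,\bK_0$ are symmetric matrices.
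\end{itemize}
Fix $s\in(-\fm,\fm)$ and put $w_s:=e^{2E(s)}$.

\begin{lemma}[Decoupling]\label{lem:dec}
There is a $c>0$ with the following property. For $|w|<w_se^c$ and $|\operatorname{Re}\zeta-s|<c$, the entries of $\bK,\bK_0,\bL,\bR,\bN$ converge absolutely and are $O(e^{-c|r-r'|})$, and the entries of $\bV$ are $O(e^{-c(|r|+|r'|)})$.
\end{lemma}

\begin{proof}
Since $n$, $|Y|$, and $|r-r'|$ are at most $|\bw|$, the bounds on $\bK,\bL,\bR,\bN$ follow from Proposition~\ref{pro:gap}.

Let $\delta\in(0,1/2)$ and consider bridges with $|\bw|\leq\delta|r|$. The two walks are at distance at least $|r|/2$, so $\tau=\tau^1+\tau^2$ with disjoint supports. The free pair has weight $e^{F(\tau^1)+F(\tau^2)}$ and intensities $U_{ij}(\tau^1)+U_{ij}(\tau^2)$. By Lemma~\ref{lem:mix},
\[
|F_{ij}(\tau)-F_{ij}(\tau^1)-F_{ij}(\tau^2)|\leq Cr^2e^{-\fm|r|/2},
\]
and at most $r^2$ pairs $(i,j)$ are involved. So the two weights agree up to a factor $1+O(e^{-\fm|r|/3})$, and the laws of the links agree up to total variation $O(e^{-\fm|r|/3})$.

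Letting $r\to\infty$ and using Fatou's lemma, we find that irreducible free bridges also obey Proposition~\ref{pro:gap}. This gives the bound on $\bK_0$. It also shows that bridges with $|\bw|>\delta|r|$ contribute $O(e^{-c\delta|r|})$ to both $\bK$ and $\bK_0$.

Since $Q(\omega)\leq b^{|\omega|}$, the free bridges with $|\bw|\leq\delta|r|$ have total weight at most $Ce^{C\delta|r|}$, including the factor $|w^ne^{\zeta Y}|$. For small $\delta$ we conclude that $\bV(r,r')=O(e^{-c|r|})$. Combine this with the bound $O(e^{-c|r-r'|})$.
\end{proof}

Take $\varepsilon:=c/2$, with $c$ as in Lemma~\ref{lem:dec}. Let $\cH_\pm$ be the Hilbert space of functions on $\Z_{\geq1}$ with $\sum_r|f(r)|^2e^{\mp2\varepsilon r}<\infty$. Then $\bV^-:\cH_+\to\cH_-$ is Hilbert--Schmidt, and any matrix with entries $O(e^{\varepsilon(r+r')/2})$ is bounded from $\cH_-$ to $\cH_+$. Put
\[
\Sigma:=\{(w,s+i\theta):|w|\leq w_s,\ |\theta|\leq\pi/2\};\qquad\kappa:=\sqrt{1-we^{-2E(\zeta)}}.
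\]

\begin{definition}
A scalar or operator-valued power series in $w$ is \emph{admissible} if it continues holomorphically in $(w,\zeta)$ to a neighbourhood of $\Sigma\setminus\{(w_s,s)\}$, and if near $(w_s,s)$ it is a function of $(\kappa,\zeta)$ holomorphic at $(0,s)$.
\end{definition}

Admissibility is preserved by sums and products. It is preserved by inversion if the inverse exists at every point of $\Sigma$.

\begin{lemma}[The free pair]\label{lem:free}
The operator $\bB_0^-:\cH_-\to\cH_+$ is admissible, and at $(\kappa,\zeta)=(0,s)$,
\begin{equation}\label{eq:freeder}
\partial_\kappa\bB_0^-(r,r')=-a(s)^2|E''(s)|^{-3/2}\,rr'.
\end{equation}
On $\Sigma$, the series $\bB_0^-(r,r')$ converges absolutely, and the sum of the moduli of its terms is at most $Cr'\log(2r)$.
\end{lemma}

\begin{proof}
Fourier inversion in $r'-r$ gives
\[
\bB_0^-(r,r')=\frac1\pi\int_{-\pi}^\pi\sum_{n\geq0}w^n\,\hat\sB_n(\zeta+ip)\hat\sB_n(\zeta-ip)\sin(pr)\sin(pr')\dd p.
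\]
On $\Sigma$, Equation~\eqref{eq:B2} bounds $|w^n\hat\sB_n(\zeta+ip)\hat\sB_n(\zeta-ip)|$ by $Ce^{-cn(\theta^2+p^2)}$. This gives holomorphy near the points with $\theta\neq0$. It also gives the last claim, because $\int_0^\pi|\sin(pr)\sin(pr')|p^{-2}\dd p\leq Cr'\log(2r)$.

Now let $\zeta$ be near $s$ and let $\delta$ be small. By~\eqref{eq:B1} and~\eqref{eq:B2}, $\bB_0^-$ equals a function holomorphic on a disc of radius larger than $w_s$, plus
\[
\frac1\pi\int_{-\delta}^\delta\frac{a(\zeta+ip)a(\zeta-ip)\sin(pr)\sin(pr')}{1-we^{-E(\zeta+ip)-E(\zeta-ip)}}\dd p.
\]
For $\zeta=s$ and $|w|\leq w_s$, the denominator vanishes only at $(w,p)=(w_s,0)$. It remains to study this point.

Substitute $1+v^2=e^{E(\zeta+ip)+E(\zeta-ip)-2E(\zeta)}$, where $v=\sqrt{-E''(\zeta)}\,p+O(p^3)$ is odd in $p$. The denominator becomes $(v^2+\kappa^2)/(1+v^2)$. For real $\zeta$ and small $\kappa>0$, the integral is
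\[
\int_{-v_0}^{v_0}\frac{J(v^2)}{v^2+\kappa^2}\dd v=\int_{-v_0}^{v_0}\frac{J(v^2)-J(-\kappa^2)}{v^2+\kappa^2}\dd v+\frac{J(-\kappa^2)}{\kappa}\Big(\pi-2\arctan\frac\kappa{v_0}\Big).
\]
Here $v_0$ and $J$ depend holomorphically on $\zeta$. The function $J$ is holomorphic on a small disc containing $[0,v_0^2]$, with entries $O(e^{\varepsilon(r+r')/2})$, and
\[
J(0)=0;\qquad\pi J'(0)=a(\zeta)^2(-E''(\zeta))^{-3/2}rr'.
\]
The right side of the identity is therefore holomorphic in $(\kappa,\zeta)$ at $(0,s)$. Its part which is odd in $\kappa$ is $\pi J(-\kappa^2)/\kappa$, and~\eqref{eq:freeder} follows.
\end{proof}

The next lemma excludes pinning. Its proof adapts the ground state argument for recurrent Schr\"odinger operators.

\begin{lemma}[No threshold state]\label{lem:thr}
Let $\bK_*:=\bK(w_s,s)$. Suppose that $f:\Z\to[0,\infty)$ satisfies $f\leq\bK_*f$, $f(0)=0$, and $f(r)=O(\log(2+|r|))$. Then $f=0$.
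\end{lemma}

\begin{proof}
For $0<w<w_s$, the symmetric nonnegative matrix $\bB(w,s)$ has bounded row sums by~\eqref{eq:mass}. It is therefore bounded on $\ell^2(\Z)$. It dominates every power of the symmetric nonnegative matrix $\bK(w,s)$ entrywise, so $\|\bK(w,s)\|\leq1$. Letting $w\uparrow w_s$, we see that $\mathcal E(f_1,f_2):=\langle f_1,(1-\bK_*)f_2\rangle$ is positive semidefinite.

Let $\chi(r):=(1-|r|/M)_+$. By symmetry of $\bK_*$,
\[
\mathcal E(\chi f,\chi f)=\sum_r\chi(r)^2f(r)\,(f-\bK_*f)(r)+\frac12\sum_{r,r'}\bK_*(r,r')f(r)f(r')\big(\chi(r)-\chi(r')\big)^2.
\]
The first sum is nonpositive. The second is $O(M^{-1}\log^2M)$ by Lemma~\ref{lem:dec}. The Cauchy--Schwarz inequality then gives $\mathcal E(\delta_0,\chi f)\to0$ as $M\to\infty$. Since $f(0)=0$, this says that $(\bK_*f)(0)=0$. Bridges of width one make every entry of $\bK_*$ positive, so $f=0$.
\end{proof}

For $r\geq1$, let $D_r(n,y)$ be the coefficient of $w^ne^{2\zeta y}$ in $\bB^-(r,r)$. By~\eqref{eq:D}, for $n\geq1$, the number $D(n,y)$ is the same coefficient in $2\bG^-(1,1)$.

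\begin{proposition}[Pair estimate]\label{pro:pair}
There are real-analytic functions $H$ and $H_r$ on $(-\fm,\fm)$ such that, locally uniformly in $s=s(x)$ with $x=(n,y)$,
\[
D(x)=n^{-2}e^{-2\nu(x)}\big(H(s)+O(1/n)\big);\qquad D_r(x)=n^{-2}e^{-2\nu(x)}\big(H_r(s)+O(1/n)\big).
\]
For each $s$, there is an $r$ with $H_r(s)>0$.
\end{proposition}

\begin{proof}
We first show that $1-\bB_0^-\bV^-$ is invertible on $\cH_+$ at each point of $\Sigma$. Since $\bV^-$ is compact, it suffices to prove injectivity. Suppose that $f=\bB_0^-\bV^-f$. The function $\bV^-f$ decays exponentially, so $f(r)=O(\log(2r))$ by Lemma~\ref{lem:free}. By absolute convergence, the identity $(1-\bK_0^-)\bB_0^-=1$ holds on $\Sigma$. Hence $(1-\bK_0^-)f=\bV^-f$, that is, $f=\bK^-f$. Extend $f$ to an odd function on $\Z$. Then $f=\bK f$, so $|f|\leq\bK_*|f|$, and Lemma~\ref{lem:thr} gives $f=0$.

Thus $\bS:=(1-\bB_0^-\bV^-)^{-1}$ is admissible. The resolvent identity $\bB=\bB_0+\bB_0\bV\bB$, valid for small $|w|$, shows that $\bB^-=\bS\bB_0^-$ is admissible. The row $\bL^-(1,\cdot)$ and the column $\bR^-(\cdot,1)$ lie in $\cH_-$, so $\bG^-(1,1)$ is admissible by~\eqref{eq:ren2}.

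Consider any scalar admissible series. By compactness of $\Sigma$, Equation~\eqref{eq:FO} applies in the variable $z=we^{-2E(\zeta)}$, uniformly for $\zeta$ near $s$. When $\theta$ is bounded away from zero, the radius of convergence is uniformly larger than $w_s$. These are the hypotheses of Lemma~\ref{lem:inv} with $\ell=2$ and $\alpha=3/2$. We obtain both expansions, with amplitudes equal to positive multiples of minus the $\kappa$-derivatives at $(0,s)$.

Finally, $\bV$ depends on $\kappa$ only through $\kappa^2$, and $\bS=1+\bB^-\bV^-$ has transpose $1+\bV^-\bB^-$. At $(\kappa,\zeta)=(0,s)$ we therefore have
\[
\partial_\kappa\bB^-=\bS\,(\partial_\kappa\bB_0^-)\,\bS^{\mathsf T}.
\]
By~\eqref{eq:freeder}, $H_r(s)$ is a positive multiple of $\phi(r)^2$, where $\phi$ is the image under $\bS$ of the function $r\mapsto r$. The function $\phi$ is real, and it is nonzero because $\bS$ is invertible.
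\end{proof}

\section{The height covariance}\label{sec:cov}

\begin{lemma}[Polygon estimate]\label{lem:low}
For all $r,n\geq1$ and $y\in\Z$, we have $\Cov(n,y)\geq c^{2r+2}D_r(n,y)$.
\end{lemma}

\begin{proof}
Work in the strip formed by the columns $0,\dots,n-1$. Put $u_1:=(0,r)$, $u_2:=(0,0)$, $v_1:=(n-1,y+r)$, and $v_2:=(n-1,y)$. By planarity, Fomin's identity applies. It shows that $D_r(n,y)$ is the total $Q$-weight of the pairs $\omega^1:u_1\to v_1$ and $\omega^2:u_2\to v_2$ in the strip with $\omega^2\cap\LE(\omega^1)=\varnothing$.

Given such a pair, let $\omega$ be the concatenation of:
\begin{itemize}
\item the vertical path from $(-1,0)$ to $(-1,r)$;
\item the walk $\omega^1$;
\item the vertical path from $(n,y+r)$ to $(n,y)$;
\item the reversal of $\omega^2$.
\end{itemize}
The map $(\omega^1,\omega^2)\mapsto\omega$ is injective, and $Q(\omega)\geq c^{2r+2}Q(\omega^1,\omega^2)$ by~\eqref{eq:fe}.

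Since $\omega^2$ avoids $\LE(\omega^1)$, both vertical paths survive in $\LE(\omega)$. The edge from $(0,0)$ to $(-1,0)$ closes $\LE(\omega)$ into a polygon. This polygon crosses the leftward ray from the face $(-1,0)$ exactly once, and likewise the rightward ray from the face $(n-1,y)$. It therefore surrounds both faces. They differ by $(n,y)$, so~\eqref{eq:cov} completes the proof.
\end{proof}

\begin{proof}[Proof of Equation~\eqref{eq:mainC}]
Since $\Cov$ decays exponentially, summation by parts gives
\[
\Cov(x)=\sum_{j\geq1}j\,D(x+je_1).
\]
Let $x=(n,y)$ with $s=s(x)$ in a compact interval. Then $s(x+je_1)$ lies between $0$ and $s$, so Proposition~\ref{pro:pair} applies uniformly to all terms. Since $(E(s),s)\in\cW$, we have $\nu(x+je_1)\geq\nu(x)+jE(s)$, and the terms with $j>\sqrt n$ are negligible. For $j\leq\sqrt n$,
\[
\nu(x+je_1)=\nu(x)+jE(s)+O(j^2/n);\qquad s(x+je_1)=s+O(j/n).
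\]
Using $\sum_{j\geq1}je^{-2jE}=1/(4\sinh^2E)$, we obtain
\[
\Cov(x)=n^{-2}e^{-2\nu(x)}\Big(\frac{H(s)}{4\sinh^2E(s)}+O(1/n)\Big).
\]
Given $s$, choose $r$ with $H_r(s)>0$ and let $x\to\infty$ with $s(x)\to s$. Lemma~\ref{lem:low} shows that $H(s)>0$. This proves~\eqref{eq:mainC} in a cone containing $\{|y|\leq n\}$, and the lattice symmetries give the other directions. The proof of Theorem~\ref{thm:main} is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:an}}\label{sec:an}

Return to finite volume, with $T\in[0,b]^\Lambda$. For complex $\gamma$, let $Z^\gamma_T$ be the partition function with $A$ replaced by $\gamma A$. Thus $Z^\gamma_T=Z_{\gamma T}$ for $\gamma>0$. The next lemma uses that the boundary of a planar box is one-dimensional, an idea familiar from~\cite{MOS94}.

\begin{lemma}[Zero-free disc]\label{lem:zero}
There is a $\delta>0$ such that $Z_T^\gamma\neq0$ for all $\Lambda$, $T$, and $|\gamma-1|\leq\delta$. Moreover, $\log(Z^\gamma_T/Z_T)$, with the branch vanishing at $\gamma=1$, varies by at most $1$ when $T$ is changed at one vertex.
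\end{lemma}

\begin{proof}
Put $q^\gamma_T(u):=Z_T^\gamma/Z^\gamma_{T^u}$ and $q_T:=q^1_T$, so that $1\leq q_T\leq e^{4\beta}$. We choose $\varepsilon$ small, then $R$ large, then $\delta\leq\varepsilon$ small. We prove by induction on $|\supp T|$ that
\begin{equation}\label{eq:ind}
Z^\gamma_T\neq0\quad\text{and}\quad|q_T^\gamma(u)-q_T(u)|\leq\varepsilon/4\quad\text{for all }u.
\end{equation}
Note that~\eqref{eq:ind} bounds the one-vertex variation of $\log(Z_T^\gamma/Z_T)$ by $\varepsilon$. The case $T=0$ is trivial. Fix $u\in\supp T$, and drop $u$ from the notation for $q$.

Let $S$ be the set of vertices of $\Lambda$ at $\ell^\infty$-distance $R$ from $u$. By scaling and analytic continuation, Equation~\eqref{eq:rem} holds for $Z^\gamma$ with an extra factor $\gamma^{|\omega|-1}$. Applying it successively at the vertices of $S$ gives
\[
Z^\gamma_T=\int\gamma^\ell Z^\gamma_{T'}\dd\pi;\qquad Z^\gamma_{T^u}=\int_{\mathcal A}\gamma^\ell Z^\gamma_{(T')^u}\dd\pi .
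\]
Here $\pi$ is a positive measure, independent of $\gamma$, on tuples of closed walks rooted at $S$ together with their variables $\tau$. The total number of steps is $\ell$, and $\mathcal A$ is the event that no walk visits $u$. The function $T'\leq T$ vanishes on $S$ and agrees with $T$ at unvisited vertices.

Under the probability measure $\mathbb P:=Z_{T'}\pi/Z_T$, the walks are drawn one after another. If the current function is $\tilde T$ and the next root is $v$, then the next walk equals $\omega$ with probability at most $Q_{\tilde T}(k(\omega)-1_v)$. By Lemma~\ref{lem:len} with $t=0$, its number of steps has a bounded conditional exponential moment. As $|S|\leq8R$, Jensen's and Markov's inequalities give, for small $\varepsilon$,
\begin{equation}\label{eq:loops}
\E[e^{4\varepsilon\ell}]\leq e^{C\varepsilon R};\qquad\mathbb P[\text{some walk has more than $R/2$ steps}]\leq Ce^{-cR}.
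\end{equation}

By the induction hypothesis, the quantity
\[
\Theta:=\gamma^\ell\,\frac{Z^\gamma_{(T')^u}/Z_{(T')^u}}{Z^\gamma_{T^u}/Z_{T^u}}
\]
is well defined, and $|\Theta|\leq e^{2\varepsilon\ell+8\varepsilon R}$. After division by $Z^\gamma_{T^u}$, the two expansions read $q_T^\gamma=\E[\Theta\,q^\gamma_{T'}\,q_T/q_{T'}]$ and $1=\E[\Theta\,1_{\mathcal A}\,q_T/q_{T'}]$. Hence
\[
q_T^\gamma-q_T=\E\Big[\Theta\,\frac{q_T}{q_{T'}}\,\big(q^\gamma_{T'}-q_T1_{\mathcal A}\big)\Big].
\]

Since $T'$ vanishes on $S$, the ratio $q^\gamma_{T'}$ depends only on the values of $T'$ in the box enclosed by $S$. By compactness, we may choose $\delta=\delta(R)$ such that $|q_{T'}^\gamma-q_{T'}|\leq e^{-R}$ for every such $T'$. If all walks have at most $R/2$ steps, then $\mathcal A$ occurs and $|q_{T'}-q_T|\leq Ce^{-cR}$ by Lemma~\ref{lem:mix}. The Cauchy--Schwarz inequality and~\eqref{eq:loops} now give
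\[
|q^\gamma_T-q_T|\leq Ce^{C\varepsilon R-cR},
\]
with $c,C$ independent of $\varepsilon$ and $R$. Take $\varepsilon<c/(2C)$, and then $R$ so large that this is at most $\varepsilon/4$. Then $q_T^\gamma\neq0$, and~\eqref{eq:ind} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
Decrease $\delta$ so that $(1+\delta)\beta<\beta_c$. Put $F^\gamma(\tau):=\log(Z^\gamma_{b-\tau}/Z^\gamma_b)$. By Lemma~\ref{lem:zero} and Vitali's theorem, $F^\gamma$ has an infinite-volume limit which is holomorphic in $|\gamma-1|<\delta$, with bounded one-vertex variation. Define $F^\gamma_{ij}$ and $U^\gamma_{ij}$ as in Section~\ref{sec:link}.

We have $|U_{ij}^\gamma|\leq Ca_i$ on this disc, and~\eqref{eq:U} holds on its real diameter. By the two-constants theorem, $|U^\gamma_{ij}|\leq Ca_ie^{-c(j-i)}$ for $|\gamma-1|\leq\delta/2$. On this smaller disc, the Schwarz lemma gives
\[
|U^\gamma_{ij}-U_{ij}|\leq C|\gamma-1|\,a_ie^{-c(j-i)};\qquad|F^\gamma_{ll}-F_{ll}|\leq C|\gamma-1|\,a_l.
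\]

For real $\gamma$, rescaling $\tau$ shows that the weight~\eqref{eq:weight} at inverse temperature $\gamma\beta$ is
\[
\gamma^{|\omega|}\prod_le^{F^\gamma_{ll}}\prod_{(i,j)\in I}(e^{U^\gamma_{ij}}-1)\dd\rho_{k(\omega)}(\tau).
\]
This expression is holomorphic in $\gamma$. Its modulus is at most $e^{C|\gamma-1||\omega|}$ times the weight obtained from $e^{F(\tau)}\mathrm d\rho_{k(\omega)}(\tau)$ by sampling the links with intensities $|U_{ij}^\gamma|$. By the second part of Proposition~\ref{pro:gap}, the series $\sK_{\gamma\beta}(w,\zeta)$ therefore extends holomorphically in $(w,\zeta,\gamma)$ to a neighbourhood of $(e^{E(s)},s,1)$, for each $|s|<\fm(\beta)$.

The implicit function theorem yields a positive root $w$ of $\sK_{\gamma\beta}(w,s)=1$ which is analytic in $(s,\gamma)$. Since $\sK$ has nonnegative coefficients, there is only one positive root. By Lemma~\ref{lem:disp}, it equals $e^{E_{\gamma\beta}(s)}$ whenever $|s|<\fm(\gamma\beta)$. The case $s=0$ shows that $\fm$ is analytic, and so this last condition holds for all $\gamma$ near $1$. Thus $E_\beta(s)$ is jointly analytic. As $E''<0$, the solution $s$ of $E_\beta'(s)=-y/n$ is jointly analytic too. Equation~\eqref{eq:leg} and the lattice symmetries finish the proof.
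\end{proof}

\end{document}
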